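\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\U}{\mathbf U}
\newcommand{\Ui}{\mathbf U^{\imath}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\so}{\mathfrak{so}}
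\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\hf}{\tfrac12}
\newcommand{\cu}{{\cup}}
\newcommand{\ca}{{\cap}}

\begin{document}

\title[Tensor categories of odd spin type]{Tensor categories of odd spin type via $\mathrm{i}$quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 18M20, 17B37.}
\keywords{Fusion rules, reconstruction, spin groups, iquantum groups}

\begin{abstract}
We classify the semisimple rigid monoidal categories with the fusion rules of $\Spin(2r+1)$, $r\geq2$, or of its Verlinde ring at any level $\ka\geq2$. No braiding, pivotal structure or unitarity is assumed. Every such category is a quantum group category or its twist by a $3$-cocycle on $\bZ/2$. This extends the Kazhdan--Wenzl theorem from type A to type B. The proof extracts difference operators of iGKLO shape from the fusion rules, and recovers a split iquantum group from them.
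\end{abstract}

\maketitle

\section{Introduction}

A basic problem in the theory of tensor categories asks how far a category is determined by its fusion rules. For simple Lie groups, one expects that quantum groups give all the solutions, up to a twist of the associator. Kazhdan and Wenzl \cite{KW93} proved this for $\mathrm{SL}(n)$ and its Verlinde rings, with no assumption beyond rigidity and semisimplicity. Tuba and Wenzl \cite{TW05} treated $\mathrm O(n)$ and $\mathrm{Sp}(2n)$ under the assumption that the category is braided. For pivotal categories there are results in small rank \cite{MPS17,CE23}, and a classification of singly generated Yang--Baxter planar algebras \cite{Li15}. These methods use a generator whose tensor square has very few summands. The spin module of $\Spin(2r+1)$ has $r+1$ summands in its square.

The algebra which governs tensor powers of the spin module is an iquantum group. Wenzl \cite{We12,We20} showed that the split iquantum group of type A maps onto the centralizer of $U_v(\so_{2r+1})$; see also \cite{BER24}. In a different direction, Lu, Wang and Weekes \cite{LWW25,LWW26} realized shifted iYangians and shifted affine iquantum groups by difference operators. In their iGKLO representations of split type, a generator is the sum of
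\begin{itemize}
\item raising and lowering shifts, whose coefficients factor over the adjacent nodes;
\item a constant term, which is again a product over the adjacent nodes.
\end{itemize}
They write such operators down and verify the iSerre relations.

The goal of this paper is to solve the reconstruction problem for the odd spin groups. Let $\cC$ be a semisimple rigid monoidal category with the fusion rules of $\Spin(2r+1)$, possibly truncated at a level $\ka\geq 2$. Let $S$ be its spinor object. We single out an endomorphism $B$ of $S\ot S$, and show that the fusion rules force its copies $B_i$ on $S^{\ot m}$ to have the shape just described. We then deduce the iSerre relations from the shape. The constant term is essential here: it produces the relations, and its factorization determines which quantum parameters can occur.

Our main result (Theorem~\ref{thm:main}) states that
\[
\cC\simeq\cC_v\qquad\text{or}\qquad\cC\simeq\cC_v^-,
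\]
where $\cC_v$ is the category attached to $U_v(\so_{2r+1})$ and $\cC_v^-$ is its twist by the nontrivial class in $H^3(\bZ/2,\bC^\times)$. We also determine the admissible $v$ and all coincidences in this list. In particular $\cC$ is automatically a ribbon category. As an application we find the representation categories of all compact quantum groups with the fusion rules of $\Spin(2r+1)$.

Several steps adapt classical arguments. The derivation of the iSerre relations follows the method of Terwilliger \cite{Te01} for Leonard pairs \cite{Le82}. The recursion which constrains the parameter is modeled on the one for Jones--Wenzl projections \cite{We87}. The comparison of two categories through a Markov trace is the strategy of \cite{KW93,TW05}. Proposition~\ref{prop:full} is Wenzl's duality theorem, for which we include a short proof in the generality needed.

The paper is organized as follows. Section~\ref{sec:cat} recalls the fusion rules, the quantum group categories and the iquantum group. In Section~\ref{sec:diff} we construct the difference operators and state the main theorem. Its proof occupies Sections~\ref{sec:rel}--\ref{sec:rec}.

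The braided case for $\Spin(5)=\mathrm{Sp}(4)$ is contained in \cite{TW05}, and the level $\ka=2$ was studied in \cite{AFT21}. Beyond these cases we know of no earlier classification for $\Spin(2r+1)$, even for braided categories. We do not treat $\mathrm{SO}(2r+1)$, which has no spinor object, nor type D.

\section{Categories of odd spin type}\label{sec:cat}

In this section, we fix notation and collect standard facts.

\subsection{Fusion rules}
Fix $r\geq2$ and $\ka\in\{2,3,\dots\}\cup\{\infty\}$, and put $\ell=\ka+2r-1$. Let $\ve_1,\dots,\ve_r$ be an orthonormal basis of the weight space of $\so_{2r+1}$, so that $\rho=(r-\hf,\dots,\hf)$. Set
\[
\Pi=\{\la\in\bZ^r\cup(\hf+\bZ)^r\mid \la_1\geq\dots\geq\la_r\geq0,\ \la_1+\la_2\leq\ka\}.
\]
Let $\cR$ be the representation ring of $\Spin(2r+1)$ if $\ka=\infty$, and the Verlinde ring of level $\ka$ otherwise. It is commutative, with a basis of self-dual elements $L_\la$, $\la\in\Pi$. It is generated by
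\[
S=L_{(\frac12,\dots,\frac12)},\qquad \La_j=L_{\ve_1+\dots+\ve_j}\quad(0\leq j\leq r).
\]
We write $V=\La_1$ and $N(\la)=\{\mu\in\Pi\mid\mu-\la\in\{\pm\hf\}^r\}$. The Brauer--Klimyk rule, in the Kac--Walton form if $\ka<\infty$, gives
\begin{align}
&L_\la\ot S=\bigoplus_{\mu\in N(\la)}L_\mu,\qquad\text{in particular}\quad S\ot S=\bigoplus_{j=0}^r\La_j,\label{eq:S}\\
&L_\la\ot V=\bigoplus_{\mu=\la\pm\ve_i\in\Pi}L_\mu\ \oplus\ \begin{cases}L_\la,&\la_r>0,\\0,&\la_r=0,\end{cases}\label{eq:V}\\
&L_{n\ve_1}\subset L_{n\ve_1}\ot\La_2,\qquad 1\leq n<\ka.\label{eq:ad}
\end{align}
For \eqref{eq:ad}, note that $\La_2$ is the adjoint module. The multiplicity of $L_\la$ in $L_\la\ot\La_2$ is thus $r$ minus the number of vanishing Dynkin labels of $\la$, the affine label being included if $\ka<\infty$.

\begin{dfn}
A \emph{category of spin type} is a semisimple rigid $\bC$-linear monoidal category $\cC$, with simple unit $\one$ and finite-dimensional morphism spaces, together with an isomorphism of based rings $K_0(\cC)\cong\cR$. Equivalences are required to be monoidal and to respect these isomorphisms.
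\end{dfn}

We denote the simple objects by $L_\la$, and we take $\cC$ to be strict when convenient. It is $\bZ/2$-graded by $2\la_1\bmod 2$. Its \emph{twist} $\cC^-$ is obtained by changing the sign of the associator on triples of odd objects. This is again of spin type.

\subsection{Quantum group categories}
Let $\cQ_\infty$ consist of $1$ and of all $q\in\bC^\times$ which are not roots of unity. For $\ka<\infty$ let $\cQ_\ka$ be the set of primitive $2\ell$-th roots of unity. Given $q\in\cQ_\ka$, choose $v$ with $v^2=q$, taking $v=1$ if $q=1$. Consider $U_v(\so_{2r+1})$, where $v$ is the parameter of the short simple root.

If $\ka=\infty$, let $\cC_v$ be the category of finite-dimensional modules of type $1$; thus $\cC_1=\operatorname{Rep}\Spin(2r+1)$. If $\ka<\infty$, let $\cC_v$ be the semisimplified category of tilting modules. In all cases $\cC_v$ is a category of spin type. It is a ribbon category, whose ribbon twist acts on $L_\la$ by $q^{(\la,\la+2\rho)}$ for a fixed choice of $q^{1/4}$; see \cite{AP95,BK01,Sa06}.

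\subsection{The iquantum group}
For $q\in\bC^\times$ put
\[
\beta=-q-q^{-1},\qquad [n]=q^{n-1}+q^{n-3}+\dots+q^{1-n},\qquad \theta_k=(-1)^k\sum_{j=-k}^kq^j .
\]
The $\theta_k$ are determined by $\theta_{-1}=\theta_0=1$ and $\theta_{k-1}+\theta_{k+1}=\beta\theta_k$. They satisfy
\begin{align}
\theta_k^2-\theta_l^2&=(2-\beta)[k-l][k+l+1]&&(k>l\geq0),\label{eq:th1}\\
\theta_k\theta_l-\theta_{k-1}\theta_{l-1}&=(-1)^{k+l}(2-\beta)[k+l]&&(k,l\geq0).\label{eq:th2}
\end{align}

\begin{dfn}
The algebra $\Ui_m(\beta)$ is generated by $b_1,\dots,b_{m-1}$, subject to $b_ib_j=b_jb_i$ for $|i-j|>1$ and the iSerre relations
\begin{equation}\label{eq:serre}
b_i^2b_j-\beta\, b_ib_jb_i+b_jb_i^2=(2-\beta)\,b_j,\qquad |i-j|=1.
\end{equation}
\end{dfn}

For $\beta\neq2$ this is, after rescaling the generators, the split iquantum group of type A$_{m-1}$ with parameter $-q$, introduced in \cite{GK91}.

\section{Difference operators attached to a category}\label{sec:diff}

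In this section, $\cC$ is an arbitrary category of spin type. We construct the operators $B_i$, compute them in the path basis, and state the main theorem.

\subsection{The algebra $S\ot S$}
As $S$ is self-dual, there are morphisms $\cu\colon\one\to S\ot S$ and $\ca\colon S\ot S\to\one$ with
\[
(\ca\ot1)(1\ot\cu)=1_S=(1\ot\ca)(\cu\ot1).
\]
The scalar $d=\ca\circ\cu$ is nonzero by semisimplicity, and is independent of the choices. We fix $\cu_V,\ca_V$ for $V$ in the same way.

The object $A=S\ot S$ is an algebra with product $1\ot\ca\ot1$ and unit $\cu$. For every object $X$, the map $1_X\ot\ca\ot1$ makes $X\ot S$ a right $A$-module. Let $\gamma_R\colon S\ot V\to S$ be the restriction to $V\subset A$ of the action on $S$; it is nonzero. Choose a nonzero $\gamma_L\colon V\ot S\to S$, and define
\begin{equation}\label{eq:B}
B=(\gamma_R\ot\gamma_L)(1\ot\cu_V\ot1)\in\End(S\ot S).
\end{equation}
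Up to a scalar, $B$ is canonical. It is also unchanged if the tensor product of $\cC$ is reversed. Let $B_i\in\End(S^{\ot m})$ act as $B$ on the factors $i,i+1$. Let $P_k\in\End(S\ot S)$ be the idempotent with image $\La_{r-k}$. Note that $P_r=d^{-1}\cu\circ\ca$.

\subsection{The path basis}
For $\mu\in N(\la)$, fix $\iota_{\la\mu}\colon L_\mu\to L_\la\ot S$ and $\varphi_{\la\mu}\colon L_\la\ot S\to L_\mu$ with $\varphi_{\la\mu}\iota_{\la\mu}=1$. By rigidity and \eqref{eq:S},
\begin{equation}\label{eq:mate}
(1\ot\ca)(\iota_{\mu\la}\ot1)\in\bC^\times\varphi_{\la\mu},\qquad(\varphi_{\la\mu}\ot1)(1\ot\cu)\in\bC^\times\iota_{\mu\la}.
\end{equation}
The space $\Hom(L_\la,L_\nu\ot S\ot S)$ has the \emph{path basis}
\[
e_\mu=(\iota_{\nu\mu}\ot1)\iota_{\mu\la},\qquad \mu\in N(\nu)\cap N(\la).
\]

We call $\mu,\mu'\in\Pi$ \emph{adjacent} if $L_{\mu'}\subset L_\mu\ot V$. This relation is symmetric, and $\mu'=\mu$ is allowed. For each adjacent pair fix a nonzero $t_{\mu'\mu}\colon L_\mu\ot V\to L_{\mu'}$; by \eqref{eq:V} it is unique up to a scalar. Put
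\[
g_{\mu'\mu}=(t_{\mu'\mu}\ot\gamma_L)(1\ot\cu_V\ot1)\colon L_\mu\ot S\to L_{\mu'}\ot S .
\]
For adjacent $\mu,\mu'\in N(\la)$, define scalars $a^\la_{\mu'\mu}$ and $b^\la_{\mu'\mu}$ by
\[
\varphi_{\la\mu'}(1\ot\gamma_R)(\iota_{\la\mu}\ot1)=a^\la_{\mu'\mu}\,t_{\mu'\mu},\qquad g_{\mu'\mu}\,\iota_{\mu\la}=b^\la_{\mu'\mu}\,\iota_{\mu'\la}.
\]
Thus the $a^\la_{\mu'\mu}$ are the components of the action of $V$ on the $A$-module $L_\la\ot S$.

\begin{prop}\label{prop:diff}
On $\Hom(L_\la,L_\nu\ot S\ot S)$, the operator $1\ot B$ acts by
\begin{equation}\label{eq:diff}
e_\mu\longmapsto\sum_{\mu'=\mu\pm\ve_i}a^\nu_{\mu'\mu}\,b^\la_{\mu'\mu}\,e_{\mu'}\ +\ a^\nu_{\mu\mu}\,b^\la_{\mu\mu}\,e_\mu ,
\end{equation}
where $\mu'\in N(\nu)\cap N(\la)$, and the last term is present only if $\mu_r>0$. Moreover, $b^\la_{\mu'\mu}\neq0$ if and only if $a^\la_{\mu\mu'}\neq0$.
\end{prop}

\begin{proof}
By the definitions, $(1\ot B)(\iota_{\nu\mu}\ot1)=\sum_{\mu'}a^\nu_{\mu'\mu}(\iota_{\nu\mu'}\ot1)g_{\mu'\mu}$. Composing with $\iota_{\mu\la}$ and using \eqref{eq:V} gives \eqref{eq:diff}.

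Let $\pi\colon S\ot S\to V$ be the nonzero map $(1\ot\ca(\gamma_L\ot1))(\cu_V\ot1\ot1)$. Then $(1\ot\ca)(g_{\mu'\mu}\ot1)=t_{\mu'\mu}(1\ot\pi)$. Consider
\[
T=(1\ot\pi)(\iota_{\mu\la}\ot1)\iota_{\la\mu'}\colon L_{\mu'}\to L_\mu\ot V .
\]
We have $t_{\mu'\mu}T=b^\la_{\mu'\mu}(1\ot\ca)(\iota_{\mu'\la}\ot1)\iota_{\la\mu'}$, a nonzero multiple of $b^\la_{\mu'\mu}$ by \eqref{eq:mate}. Since $L_{\mu'}$ occurs once in $L_\mu\ot V$, we get $b^\la_{\mu'\mu}\neq0$ if and only if $T\neq0$.

The maps $\ca_V(\pi\ot1)$ and $\ca(1\ot\gamma_R)$ both span $\Hom(S\ot S\ot V,\one)$. Hence, by \eqref{eq:mate}, the mate $(1\ot\ca_V)(T\ot1)$ of $T$ is a nonzero multiple of $\varphi_{\la\mu}(1\ot\gamma_R)(\iota_{\la\mu'}\ot1)=a^\la_{\mu\mu'}t_{\mu\mu'}$.
\end{proof}

\begin{rem}
A summand of $S^{\ot i}$ is described by $\lfloor i/2\rfloor$ column lengths, so paths are orthogonal Gelfand--Tsetlin patterns. A step $\mu\mapsto\mu\pm\ve_j$ shifts one of these variables. Thus \eqref{eq:diff} has the shape of the split iGKLO operators in \cite[Theorem~3.1]{LWW26}, with the two neighbors $\nu,\la$ as the adjacent nodes. At this stage the coefficients are unknown.
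\end{rem}

\subsection{The classification}
We can now state our main result.

\begin{thm}\label{thm:main}
Let $r\geq2$ and $2\leq\ka\leq\infty$, and let $\cC$ be a category of spin type.
\begin{enumerate}
\item There is $q\in\cQ_\ka$, unique up to inversion, such that $B=\sum_{k=0}^r\theta_kP_k$ after rescaling $B$. For every $m$, the assignment $b_i\mapsto B_i$ defines a homomorphism $\Ui_m(\beta)\to\End(S^{\ot m})$.
\item This homomorphism is surjective, and $\cC$ is equivalent to $\cC_v$ or to $\cC_v^-$, where $v^2=q$.
\item For each $q\in\cQ_\ka$ there are exactly two categories of spin type with parameter $q^{\pm1}$, up to equivalence. They are $\cC_v$ and $\cC_v^-$, and they are distinguished by the sign of $d$.
\end{enumerate}
\end{thm}

Part (1) is proved in Section~\ref{sec:rel}, and parts (2)--(3) in Section~\ref{sec:rec}.

\begin{cor}
Every category of spin type admits a ribbon structure. For $\ka<\infty$, the number of such categories up to equivalence is Euler's $\phi(2\ell)$.
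\end{cor}

\begin{proof}
The twist $\cC_v^-$ is the diagonally graded subcategory in the product of $\cC_v$ with the semion category, and this product is ribbon. The count follows from Theorem~\ref{thm:main}(3).
\end{proof}

\section{Proof of Theorem \ref{thm:main}: the relations}\label{sec:rel}

In this section, we prove Theorem~\ref{thm:main}(1).

\subsection{Nonvanishing of the coefficients}
For subobjects $X,Y\subset A$, write $X\cdot Y$ for the image of $X\ot Y$ under the product. By \eqref{eq:V}, we have $\La_j\cdot V\subset\La_{j-1}\oplus\La_{j+1}$ for $0<j<r$, and $\La_r\cdot V\subset\La_{r-1}\oplus\La_r$. The next lemma shows that the constant term is present.

\begin{lem}\label{lem:gen}
The algebra $A$ is generated by $V$, and $\La_r\subset\La_r\cdot V$.
\end{lem}

\begin{proof}
The subalgebra generated by $V$ is $A'=\bigoplus_{j\leq h}\La_j$, for some $1\leq h\leq r$. Suppose the lemma fails. Then the $n$-th power of $V$ contains only $\La_j$ with $j\equiv n\bmod2$. So $A'=A'_0\oplus A'_1$ is a $\bZ/2$-graded algebra, with $\La_j$ of parity $j$. Put $f=[A_0']-[A_1']\in\cR$. Write the eigenvalues of a torus element on $V$ as $1,t_1^{\pm1},\dots,t_r^{\pm1}$. The alternating sum defining $f$ telescopes, so $f$ is the image in $\cR$ of the virtual character
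\begin{equation}\label{eq:f}
\text{coefficient of $z^h$ in }\ \prod_{i=1}^r(1-t_iz)(1-t_i^{-1}z).
\end{equation}

We first claim that $C'(X)=\Hom(X,X\ot A')$ is a semisimple algebra under convolution, for every object $X$. The product followed by $\ca$ is a nondegenerate pairing on $A$, for which distinct $\La_j$ are orthogonal. Let $A''=\bigoplus_{j>h}\La_j$. The pairing of $A''\cdot A'$ with $A'$ vanishes by associativity, so $A''\cdot A'\subset A''$. Likewise $A'\cdot A''\subset A''$. Hence the projection $A\to A'$ is a map of $A'$-bimodules. It induces a $C'(X)$-bimodule retraction
\[
\operatorname{pr}\colon\Hom(X,X\ot A)\cong\End(X\ot S)\longrightarrow C'(X).
\]
Let $x$ lie in the radical of $C'(X)$. As $\End(X\ot S)$ is semisimple, $x=xyx$ for some $y$ in it. Then $x=x\operatorname{pr}(y)x$, which forces $x=0$. This proves the claim.

If $X=X_0\oplus X_1$ is given a $\bZ/2$-grading, then $C'(X)$ is a graded algebra. We distinguish two cases.

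\emph{The case $\ka=\infty$.} A semisimple $\bZ/2$-graded algebra satisfies $\dim C'_0\geq\dim C'_1$. With $x=[X_0]-[X_1]$ and the Haar measure of the compact spin group, this reads $\int x^2f\geq0$. The characters are real, and span a dense subspace of the real continuous class functions. So $f\geq0$ everywhere.

Now let $0<\epsilon<1$. The polynomial $1-\epsilon(z^h+z^{2r-h})+z^{2r}$ has $2r$ roots on the unit circle, none equal to $\pm1$, because $\cos r\alpha-\epsilon\cos(r-h)\alpha$ alternates in sign at the points $\alpha\in\frac\pi r\bZ$. Its roots are therefore the $t_i^{\pm1}$ for some element of the compact torus. By \eqref{eq:f}, $f<0$ at this element, a contradiction.

\emph{The case $\ka<\infty$.} Let $\mathcal M$ be the category of direct summands of free graded right $A'$-modules $X\ot A'$. It is semisimple, since the even part of each $C'(X)$ is semisimple. It has finitely many simple objects, and $\cC$ acts on it from the left. The parity shift of $A'$ is simple and receives a nonzero map from $V\ot A'$. Hence every simple object of $\mathcal M$ is a summand of some $Y\ot A'$ with $Y$ placed in even degree. By rigidity, $\bigoplus_\la L_\la$ then acts on $K_0(\mathcal M)$ by an irreducible nonnegative matrix.

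The functions $M\mapsto\FP M_0$ and $M\mapsto\FP M_1$ on $\mathcal M$ are nonnegative eigenvectors of this matrix. So they are proportional, by the Perron--Frobenius theorem. The parity shift interchanges them, so they are equal. Taking $M=A'$ gives $\FP f=0$.

On the other hand, $\FP$ is evaluation at $t_i=q_0^{2i-1}$ with $q_0=e^{\pi\sqrt{-1}/\ell}$. By \eqref{eq:f}, $(-1)^h\FP f$ is the Gaussian binomial coefficient $\binom{2r}{h}_{q_0}$. This is nonzero since $2r<\ell$, a contradiction.
\end{proof}

We say that the step from $\mu$ to an adjacent $\mu'$ in $N(\la)$ is \emph{active} if $a^\la_{\mu'\mu}\neq0$.

\begin{lem}\label{lem:conn}
Any element of $N(\la)$ can be reached from any other by a sequence of active steps.
\end{lem}

\begin{proof}
By \eqref{eq:mate}, the action map $L_\mu\ot A\to L_\la\ot S$ is a nonzero multiple of $\varphi_{\mu\la}\ot1$, so it is surjective. Thus each summand $L_\mu$ generates the $A$-module $L_\la\ot S$. Now use that $V$ generates $A$.
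\end{proof}

\subsection{Two tridiagonal matrices}
Write $B=\sum_k\vartheta_kP_k$. Let $X$ and $Y$ be the operators $B_1$ and $B_2$ on $\Hom(S,S^{\ot3})$. This space has an \emph{$X$-basis}, whose $k$-th vector spans $\Hom(S,\La_{r-k}\ot S)$, and a \emph{$Y$-basis}, whose $k$-th vector spans $\Hom(S,S\ot\La_{r-k})$. Here $0\leq k\leq r$. Each operator is $\operatorname{diag}(\vartheta_0,\dots,\vartheta_r)$ in its own basis. Call $(k,l)$ an \emph{edge} if $|k-l|=1$ or $k=l=0$.

\begin{lem}\label{lem:tri}
The $(k,l)$ entry of $Y$ in the $X$-basis is nonzero if and only if $(k,l)$ is an edge. The same holds for $X$ in the $Y$-basis. The numbers $\vartheta_0^2,\dots,\vartheta_r^2$ are nonzero and distinct.
\end{lem}

\begin{proof}
Apply Proposition~\ref{prop:diff} with $L_\nu=L_\la=S$. The adjacency graph on $\La_0,\dots,\La_r$ is a path with a loop at $\La_r$. All steps along the path are active in both directions by Lemma~\ref{lem:conn}, and the loop is active by Lemma~\ref{lem:gen}. This proves the first statement. The second follows by reversing the tensor product.

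Let $(y_{kl})$ be the matrix of $Y$ in the $X$-basis, and let $\psi$ be an eigenvector with eigenvalue $t$. The rows $r,r-1,\dots,1$ of $Y\psi=t\psi$ express $\psi_k$ as $\psi_r$ times a polynomial in $t$ of the parity of $r-k$. So the eigenspaces are lines, and the $\vartheta_k$ are distinct.

Suppose $-t$ is also an eigenvalue, where $t=0$ is allowed. Its eigenvector is then $((-1)^k\psi_k)_k$. Row $0$ gives $y_{00}\psi_0\pm y_{01}\psi_1=\pm t\psi_0$ for both signs. As $y_{00}\neq0$, we get $\psi_0=0$. The rows $0,1,\dots$ then give $\psi=0$, which is absurd.
\end{proof}

\begin{lem}\label{lem:band}
Let $z$ be a function on the edges. Let $Z$ be the operator whose matrix in the $Y$-basis is obtained from that of $X$ by multiplying the $(k,l)$ entry by $z(k,l)$. Suppose that the $(k,l)$ entry of $Z$ in the $X$-basis vanishes for $|k-l|>n$. Then there are polynomials $f,g$ of degree at most $n$ with
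\[
z(k,l)=f(\vartheta_k)+g(\vartheta_l)\quad\text{on all edges},\qquad Z=f(Y)X+Xg(Y).
\]
\end{lem}

\begin{proof}
Regard the edges as a bipartite graph on two copies of $\{0,\dots,r\}$. This graph is a path. So the first equation has a solution with $f,g$ of degree at most $r$, and the second equation follows from it.

Let $s$ be the larger of the two degrees, and let $f_s,g_s$ be the coefficients in degree $s$. Suppose $s>n$. In the $X$-basis, the entries $(0,s)$ and $(s,0)$ of $Y^s$ are nonzero, while those of lower powers vanish. These entries of $Z$ therefore give
\[
f_s\vartheta_s+g_s\vartheta_0=0=f_s\vartheta_0+g_s\vartheta_s.
\]
Since $\vartheta_s^2\neq\vartheta_0^2$, we get $f_s=g_s=0$, a contradiction.
\end{proof}

\subsection{The iSerre relations}
From now on we rescale $B$ so that $\vartheta_0=1$. Apply Lemma~\ref{lem:band} to $Z=YXY$, with $z(k,l)=\vartheta_k\vartheta_l$ and $n=2$. As $z$ is symmetric, we may replace both $f$ and $g$ by their average $h(t)=h_2t^2+h_1t+h_0$. Thus
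\[
\vartheta_k\vartheta_l=h(\vartheta_k)+h(\vartheta_l)\quad\text{on all edges},\qquad YXY=h(Y)X+Xh(Y).
\]

Compare the $(r-1,r)$ entries in the $X$-basis. Since $r\geq2$, no walk along two edges joins $r$ to $r-1$. We obtain $h_1(\vartheta_{r-1}+\vartheta_r)=0$, so $h_1=0$ by Lemma~\ref{lem:tri}. Also $h_2\neq0$, for otherwise $\vartheta_0\vartheta_1=\vartheta_0^2$. Put $\beta=h_2^{-1}$. Evaluating the constant $h_0$ on the edge $(0,0)$, we find
\begin{equation}\label{eq:quad}
\vartheta_k^2-\beta\vartheta_k\vartheta_l+\vartheta_l^2=2-\beta\qquad\text{on all edges}.
\end{equation}

For $k<r$, the two values $\vartheta_l$ with $(k,l)$ an edge are distinct roots of this quadratic equation. So their sum is $\beta\vartheta_k$. Writing $\beta=-q-q^{-1}$, we conclude that $\vartheta_k=\theta_k$ for $0\leq k\leq r$. The pair $q^{\pm1}$ is determined by $\beta=1+\vartheta_1$, and $q\neq-1$ since $\vartheta_1\neq\vartheta_0$.

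By \eqref{eq:diff} with $L_\nu=S$ and $\la$ arbitrary, $(P_k\ot1)B_2(P_l\ot1)=0$ in $\End(S^{\ot3})$ unless $(k,l)$ is an edge. Hence \eqref{eq:quad} gives
\[
B_1^2B_2-\beta B_1B_2B_1+B_2B_1^2=(2-\beta)B_2 .
\]
The relation with $B_1,B_2$ interchanged follows by reversing the tensor product. Therefore $b_i\mapsto B_i$ defines a homomorphism $\Ui_m(\beta)\to\End(S^{\ot m})$.

\subsection{The constant term and the parameter}\label{ssec:const}
It remains to show that $q\in\cQ_\ka$. By Lemma~\ref{lem:tri} and \eqref{eq:th1},
\begin{equation}\label{eq:small}
[j]\neq0\qquad\text{for }1\leq j\leq2r .
\end{equation}

Put $\la^n=n\ve_1$ for $0\leq n\leq\ka$, and $\mu^n=(n+\hf,\hf,\dots,\hf)$ for $0\leq n<\ka$, where $n$ is always finite. Then $N(\la^n)$ consists of those of $\mu^{n-1},\mu^n$ which are defined. Consider $1\ot B$ on
\[
H_n=\Hom(L_{\la^n},L_{\la^n}\ot S\ot S),
\]
and let $u_n$ and $u_n'$ be its diagonal entries at $e_{\mu^n}$ and $e_{\mu^{n-1}}$.

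The space $H_0$ is a line, coming from $\La_0\subset S\ot S$. So is $H_\ka$ if $\ka<\infty$. For $1\leq n<\ka$ the space $H_n$ is two-dimensional, and by \eqref{eq:ad} the eigenvalues are $\theta_r$ and $\theta_{r-2}$. Hence
\begin{equation}\label{eq:u1}
u_0=\theta_r,\qquad u_n+u_n'=\beta\theta_{r-1}\quad(1\leq n<\ka),\qquad u'_\ka=\theta_r\quad(\ka<\infty).
\end{equation}

Next let $\{\nu,\la\}=\{\la^n,\la^{n+1}\}$ and $\mu=\mu^n$. The space $\Hom(L_\la,L_\nu\ot S\ot S)$ is spanned by $e_\mu$, and comes from $V\subset S\ot S$. So \eqref{eq:diff} gives $a^\nu_{\mu\mu}b^\la_{\mu\mu}=\theta_{r-1}$. Multiply these two equations and regroup the four factors. We obtain
\begin{equation}\label{eq:u2}
u_n\,u'_{n+1}=\theta_{r-1}^2\neq0\qquad(0\leq n<\ka).
\end{equation}
By induction, \eqref{eq:u1}--\eqref{eq:u2} and the recurrence for $\theta_k$ yield
\begin{equation}\label{eq:u3}
\theta_{r+n}\neq0,\qquad u_n=\frac{\theta_{r-1}\theta_{r+n}}{\theta_{r+n-1}}\qquad(0\leq n<\ka).
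\end{equation}

For $1\leq n<\ka$, we have $B=\theta_{r-2}+(\theta_r-\theta_{r-2})P_r$ on $H_n$. The diagonal entries of $P_r=d^{-1}\cu\circ\ca$ are nonzero by \eqref{eq:mate}. So $u_n\neq\theta_{r-2}$. By \eqref{eq:u3} and \eqref{eq:th2}, this means $[n+2r-1]\neq0$. Together with \eqref{eq:small}, we get
\[
[j]\neq0\qquad\text{for }1\leq j<\ell .
\]
If $\ka=\infty$, this and $q\neq-1$ show that $q\in\cQ_\infty$.

Let $\ka<\infty$. Then $u_{\ka-1}\theta_r=\theta_{r-1}^2$, which is $[\ell]=0$ by \eqref{eq:u3} and \eqref{eq:th2}. So $q^2$ has order $\ell$. If $q$ had order $\ell$, then $\ell$ would be odd, $\ka$ would be even, and $\theta_{(\ell-1)/2}=0$. As $(\ell-1)/2=r+\frac\ka2-1$, this contradicts \eqref{eq:u3}. Hence $q\in\cQ_\ka$, and Theorem~\ref{thm:main}(1) is proved.

\section{Proof of Theorem \ref{thm:main}: the reconstruction}\label{sec:rec}

In this section, we prove Theorem~\ref{thm:main}(2)--(3). We first study $\cC_v$, to which Section~\ref{sec:rel} applies, and then compare an arbitrary $\cC$ with it.

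\subsection{The parameter of $\cC_v$}

\begin{lem}\label{lem:param}
The categories $\cC_v$ and $\cC_v^-$ have $\beta=-v^2-v^{-2}$, and opposite values of $d$.
\end{lem}

\begin{proof}
Twisting changes \eqref{eq:B} at most by a sign, so it preserves the normalized $B$ and hence $\beta$. It changes the sign of the zigzag identities for $S$, so it replaces $d$ by $-d$.

Write the braiding of $\cC_v$ on $S\ot S$ as $c=\sum_k\xi_kP_k$. Naturality gives $c_1c_2B_1=B_2c_1c_2$. On $\Hom(S,S^{\ot3})$ we may thus put
\[
Z=c_1^{-1}Yc_1=c_2Xc_2^{-1}.
\]
Lemma~\ref{lem:band} applies with $z(k,l)=\xi_k/\xi_l$ and $n=1$. It gives $Z=a_1YX+a_2XY+a_0X$, where $\xi_k/\xi_l=a_1\theta_k+a_2\theta_l+a_0$ on all edges. The $(r,r)$ entry in the $X$-basis shows that $a_0=0$. The edge $(0,0)$ then gives $a_1+a_2=1$, and the edges $(0,1),(1,0)$ give
\[
\xi_0/\xi_1+\xi_1/\xi_0=\theta_0+\theta_1=\beta .
\]
The objects $\La_r$ and $\La_{r-1}$ are the top summand of $S\ot S$ and the one whose highest weight is lower by the short simple root. The computation for $U_v(\mathfrak{sl}_2)$ on $\bC^2\ot\bC^2$ therefore gives $\xi_1/\xi_0=-v^{-2}$.
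\end{proof}

\subsection{Generation of the endomorphism algebras of $\cC_v$}
We order $N(\la)$ coordinatewise. Within a block of equal entries of $\la$, the signs in $\mu-\la$ must be nonincreasing, and they are all positive on a block of zeros. Dominance imposes no other condition. So $N(\la)$ is a lower set in a product of chains, and each covering relation adds some $\ve_i$. Its least element is
\[
\la^\flat=(|\la_1-\hf|,\dots,|\la_r-\hf|).
\]

\begin{lem}\label{lem:active}
In $\cC_v$, every step $\mu\to\mu\pm\ve_i$ within $N(\la)$ is active.
\end{lem}

\begin{proof}
Let $\alpha=\pm\ve_i$ and $\alpha'=\pm\ve_j$ with $i\neq j$. Suppose that $\mu$, $\mu+\alpha$, $\mu+\alpha'$ and $\mu''=\mu+\alpha+\alpha'$ lie in $N(\la)$. We claim that if both steps of the route from $\mu$ to $\mu''$ through $\mu+\alpha$ are active, then so are both steps of the route through $\mu+\alpha'$.

Suppose not. Let $\Phi\colon L_\mu\ot V\ot V\to L_{\mu''}$ be the component of the twofold action of $V$ on $L_\la\ot S$. It is the sum of the contributions of the two routes. So it is nonzero and factors through $L_{\mu+\alpha}\ot V$.

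We have $V\ot V=\one\oplus\La_2\oplus L_{2\ve_1}$, and $L_{2\ve_1}$ does not occur in $A$. By associativity, and since $\mu''\neq\mu$, the map $\Phi$ also factors through $L_\mu\ot\La_2$. Thus $\Phi(1\ot c_{V,V})=\xi\Phi$ for a scalar $\xi$, and the ribbon twists give $\xi^2=q^{-2}$.

Let $J_1$ be the double braiding of $L_\mu$ with the first copy of $V$, and $J_2$ that of $L_\mu\ot V$ with the second copy. Then $J_2=(1\ot c_{V,V})J_1(1\ot c_{V,V})$. The first factorization of $\Phi$ gives
\[
\Phi J_1=q^{2(\mu+\rho,\alpha)+1-2r}\,\Phi,\qquad \Phi J_2=q^{2(\mu+\rho,\alpha')+1-2r}\,\Phi .
\]
Hence $q^{2n}=1$, where $n=(\mu+\rho,\alpha'-\alpha)+1=(\mu+\alpha'+\rho,\alpha'-\alpha)$.

If $q=1$, we use instead the Casimir tensor $\Omega$, which acts by $-1$ on $\La_2$. The identity $\Omega_{12}+\Omega_{13}=\Omega_{1,23}$ is replaced by $\Omega_{12,3}=(1\ot c_{V,V})\Omega_{12}(1\ot c_{V,V})+\Omega_{23}$, and the same comparison gives $n=0$.

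But $\mu+\alpha'\in\Pi$ and $\alpha'-\alpha$ is a long root. So $n$ is an integer with $0<|n|<\ell$. This is a contradiction in all cases, and the claim follows.

Now let $\mu,\mu+\ve_i\in N(\la)$. By Lemma~\ref{lem:conn} there is a walk of active steps from $\mu$ to $\mu+\ve_i$, and we may delete its loops. Consider an up-step followed by a down-step. If they lie in the same chain, they cancel. Otherwise the claim lets us interchange them, as $N(\la)$ is a lower set. After finitely many moves, the walk first descends to some $\sigma\leq\mu$ and then ascends to $\mu+\ve_i$.

By the claim again, we may reorder the ascending part, inside the interval from $\sigma$ to $\mu+\ve_i$, so that it ends with $\mu\to\mu+\ve_i$. So this step is active. For the opposite step, start with a walk from $\mu+\ve_i$ to $\mu$ and reorder its descending part.
\end{proof}

\begin{prop}[cf.\ \cite{We12,We20}]\label{prop:full}
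In $\cC_v$, the algebra $\End(S^{\ot m})$ is generated by $B_1,\dots,B_{m-1}$.
\end{prop}

\begin{proof}
Let $\Pi_m=\{\la\in\Pi\mid\la_1\leq\frac m2,\ 2\la_1\equiv m\bmod2\}$. For $m\geq1$ and $\la\in\Pi_m$ we have $\la^\flat\in\Pi_{m-1}$. So $\Pi_m$ is the set of highest weights of $S^{\ot m}$. It suffices to show that the spaces $M^m_\la=\Hom(L_\la,S^{\ot m})$, $\la\in\Pi_m$, are irreducible and pairwise nonisomorphic under the $B_i$.

We use induction, the case $m\leq1$ being trivial. Under $B_1,\dots,B_{m-2}$, the space $M^m_\la$ is the sum of the nonisomorphic irreducible modules $M^{m-1}_\mu$, for $\mu\in N(\la)\cap\Pi_{m-1}$. This index set is a lower set in $N(\la)$, so it is connected by steps $\pm\ve_i$.

Let $\mu$ and $\mu'=\mu+\ve_i$ belong to it. Then $\nu=(\mu')^\flat$ lies in $\Pi_{m-2}$, and $\mu,\mu'\in N(\nu)$. By Proposition~\ref{prop:diff} and Lemma~\ref{lem:active}, $B_{m-1}$ has nonzero components between $M_\mu^{m-1}$ and $M_{\mu'}^{m-1}$ in both directions. Hence $M^m_\la$ is irreducible.

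Suppose $M^m_\la\cong M^m_{\la'}$ with $\la\neq\la'$. The two index sets agree, so $\la^\flat=(\la')^\flat$. Thus $m$ is even, and $\la,\la'$ differ only in their numbers of entries $1$ and $0$. Say $\la$ has more entries $1$.

If $\la_1\geq2$, define $\mu$ by lowering the entries $\geq2$ of $\la$ by $\hf$ and raising the others by $\hf$. Then $\mu\in N(\la)\cap\Pi_{m-1}$ and $\mu\notin N(\la')$, a contradiction.

Otherwise $L_\la=\La_j$ and $L_{\la'}=\La_{j'}$ with $j\neq j'$. Consider the subspaces on which the first $m-2$ factors of $S^{\ot m}$ fuse to $\one$. They are nonzero, and any isomorphism matches them, by induction. On them $B_{m-1}$ acts by $\theta_{r-j}$ and by $\theta_{r-j'}$, which are different.
\end{proof}

\subsection{The Markov trace}
Fix $q\in\cQ_\ka$. Let $\U_m$ be the quotient of $\Ui_m(\beta)$ by the relations $\prod_{k=0}^r(b_i-\theta_k)=0$. We also write $\U_{m-1}$ for the subalgebra generated by $b_1,\dots,b_{m-2}$. The following is a version of the monomial spanning theorem for $U^+(\mathfrak{sl}_m)$.

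\begin{lem}\label{lem:span}
For $m\geq2$, we have $\U_m=\sum_{n\geq0}\U_{m-1}\,b_{m-1}^n\,\U_{m-1}$.
\end{lem}

\begin{proof}
By induction on word length, it suffices to prove the analogous statement for the algebra $G_m$ defined by the top-degree parts of the relations. Its generators $y_i$ satisfy $y_i^{r+1}=0$, the commutation relations, and \eqref{eq:serre} with zero on the right. Put $\cF_i=\bC[y_i]$ and $p=-q$.

Let $x=y_i$ and $y=y_j$ with $|i-j|=1$. For a monomial $w$ in $x,y$, set $\chi(w)=p^{\deg_yw-2\deg_xw}$ and $D(w)=xw-\chi(w)wx$. Then $D(ww')=D(w)w'+\chi(w)wD(w')$. With $z=D(y)$, the two Serre relations say that $D(z)=0$ and $zy=p^{-1}yz$. Hence
\[
D(y^nz^s)=(-1)^{n-1}[n]\,y^{n-1}z^{s+1}.
\]
It follows that the monomials $y^nz^sx^t$ span the subalgebra generated by $x,y$.

We have $[n]\neq0$ for $1\leq n\leq r+1$. So $y^nz^s$ is a multiple of $D^s(y^{n+s})$ if $n+s\leq r+1$. In particular it vanishes if $n+s=r+1$, and hence whenever $n+s\geq r+1$. Thus the subalgebra generated by $x,y$ equals $\cF_i\cF_j\cF_i$. By symmetry it also equals $\cF_j\cF_i\cF_j$.

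Now assume $G_{m-1}=G_{m-2}\cF_{m-2}G_{m-2}$. Since $\cF_{m-1}$ commutes with $G_{m-2}$,
\[
\cF_{m-1}G_{m-1}\cF_{m-1}=G_{m-2}\,\cF_{m-1}\cF_{m-2}\cF_{m-1}\,G_{m-2}\subset G_{m-1}\cF_{m-1}G_{m-1}.
\]
So $G_{m-1}\cF_{m-1}G_{m-1}$ is a subalgebra, and it equals $G_m$.
\end{proof}

Let $\cC$ be any category of spin type with parameter $q$. Define the partial trace
\[
E\colon\End(S^{\ot m})\to\End(S^{\ot(m-1)}),\qquad E(F)=d^{-1}(1\ot\ca)(F\ot1)(1\ot\cu),
\]
and let $\operatorname{tr}=E^m\colon\End(S^{\ot m})\to\bC$. The form $\operatorname{tr}(FF')$ is nondegenerate. Indeed, rigidity identifies it with a multiple of the composition pairing between $\Hom(\one,S^{\ot2m})$ and $\Hom(S^{\ot2m},\one)$. We do not need $\operatorname{tr}$ to be cyclic.

\begin{lem}\label{lem:trace}
The number $d^2$, and the pullback of $\operatorname{tr}$ to $\U_m$, depend only on $\beta$.
\end{lem}

\begin{proof}
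Let $w_k=E(P_k)\in\End(S)=\bC$. Then $E(B^n)=\sum_kw_k\theta_k^n$. On the other hand, $E(B^n)$ is the $(r,r)$ entry of $X^n$ in the $Y$-basis, since the $r$-th basis vector is $1\ot\cu$. A closed walk of odd length at $r$ must use the loop at $0$. So Lemma~\ref{lem:tri} gives
\[
\sum_{k=0}^rw_k\theta_k^{2i+1}=0\quad(0\leq i<r),\qquad\sum_{k=0}^rw_k=1.
\]
The $\theta_k^2$ are nonzero and distinct, so the first $r$ equations have rank $r$. Hence the $w_k$ depend only on $\beta$. In particular so does $w_r=d^{-2}$.

For $F,F'\in\End(S^{\ot(m-1)})$ we have $\operatorname{tr}\big((F\ot1)B_{m-1}^n(F'\ot1)\big)=E(B^n)\operatorname{tr}(FF')$. Lemma~\ref{lem:span} and induction on $m$ finish the proof.
\end{proof}

\subsection{Completing the proof}
Let $\cC$ have parameter $q=v^2$, and let $\cC'=\cC_v$. We mark all data of $\cC'$ by a prime. By Lemmas~\ref{lem:param} and \ref{lem:trace}, we have $\beta'=\beta$ and $d'=\pm d$. Replacing $\cC$ by its twist if necessary, we assume $d'=d$. We must show that $\cC\simeq\cC'$.

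Consider the homomorphisms $\varrho\colon\U_m\to\End(S^{\ot m})$ and $\varrho'\colon\U_m\to\End(S'^{\ot m})$. The second is surjective by Proposition~\ref{prop:full}. If $\varrho(x)=0$, then Lemma~\ref{lem:trace} gives $\operatorname{tr}'(\varrho'(x)\varrho'(y))=0$ for all $y$, and so $\varrho'(x)=0$. Thus $\ker\varrho\subset\ker\varrho'$.

The two endomorphism algebras have the same dimension, since the fusion rules agree. It follows that $\varrho$ is surjective and that $\ker\varrho=\ker\varrho'$. We obtain algebra isomorphisms
\[
\Psi_m\colon\End(S^{\ot m})\to\End(S'^{\ot m}),\qquad B_i\mapsto B_i'.
\]
They are compatible with tensor products. They also match the idempotents $P_k$, which are polynomials in $B$.

We extend them to all morphisms between tensor powers. Let $m\equiv n\bmod 2$, and choose $K\geq m,n$ of the same parity. With $s=(K-m)/2$, put
\[
j_m=1\ot\cu^{\ot s}\colon S^{\ot m}\to S^{\ot K},\qquad p_m=d^{-s}\,1\ot\ca^{\ot s}\colon S^{\ot K}\to S^{\ot m}.
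\]
Then $p_mj_m=1$, and $j_mp_m=1\ot P_r^{\ot s}$ is sent by $\Psi_K$ to $j_m'p_m'$. For $f\colon S^{\ot m}\to S^{\ot n}$ define
\[
\Psi(f)=p_n'\,\Psi_K(j_nfp_m)\,j_m'.
\]
This is independent of $K$, is bijective on morphisms, and respects composition. It satisfies $\Psi(p_nFj_m)=p_n'\Psi_K(F)j_m'$ for all $F\in\End(S^{\ot K})$, and $\Psi(1_S\ot f)=1_{S'}\ot\Psi(f)$.

For tensoring on the other side, the zigzag identities give
\[
\cu\ot1=d\,(P_r\ot1)(1\ot\cu),\qquad\ca\ot1=d\,(1\ot\ca)(P_r\ot1).
\]
So $j_m\ot1=F_1j_{m+1}$ and $p_n\ot1=p_{n+1}F_2$, where $F_1,F_2$ are products of copies of $dP_r$ in various positions. The same words serve in $\cC'$, because $d=d'$. Hence $\Psi(f\ot1_S)=\Psi(f)\ot1_{S'}$.

Thus $\Psi$ is a monoidal isomorphism between the full subcategories of tensor powers of $S$ and $S'$. Every simple object is a summand of such a power, so $\Psi$ extends to a monoidal equivalence $\cC\simeq\cC'$. It preserves $S$ and the $\La_j$, so it induces the identity on $\cR$. This proves Theorem~\ref{thm:main}(2).

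Finally, $\beta$ and $d$ are invariant under equivalence. So part (3) follows from part (2) and Lemma~\ref{lem:param}. \qed

\subsection{Compact quantum groups}
We end with the analogue for odd spin groups of a problem raised by Woronowicz \cite{Wo88} for $\mathrm{SU}(n)$.

\begin{cor}
Let $\mathbb G$ be a compact quantum group with the fusion rules of $\Spin(2r+1)$, $r\geq2$. Then $\operatorname{Rep}\mathbb G$ is monoidally equivalent to $\cC_v$ or $\cC_v^-$ for some real $v>0$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main} it suffices to show that $q>0$. The adjoints of $\gamma_R,\gamma_L,\cu_V$ lie in one-dimensional morphism spaces. So they are multiples of the mates of $\gamma_R,\gamma_L$ and of $\ca_V$, and the zigzag identities show that $B^*$ is a multiple of $B$. As $\theta_0=1$, we get $B^*=B$. Hence $\beta$ is real.

The path basis is orthogonal. So the entries $u_n$, $n\geq1$, of \S\ref{ssec:const} lie between the eigenvalues $\theta_{r-2}$ and $\theta_r$. If $|q|=1$ and $q\neq1$, then $q$ is not a root of unity, and the sequence \eqref{eq:u3} is unbounded. If $q<0$, then $\beta>2$, the $\theta_k$ are positive and increasing, and $\theta_{r-1}\theta_{r+1}-\theta_r^2=\beta-2>0$. This gives $u_1>\theta_r>\theta_{r-2}$. Both cases are impossible, so $q>0$.
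\end{proof}

\begin{thebibliography}{LWW26}

\bibitem[AFT21]{AFT21} E.~Ardonne, P.~Finch and M.~Titsworth, \emph{Classification of metaplectic fusion categories}, Symmetry \textbf{13} (2021), 2102.

\bibitem[AP95]{AP95} H.~H.~Andersen and J.~Paradowski, \emph{Fusion categories arising from semisimple Lie algebras}, Comm. Math. Phys. \textbf{169} (1995), 563--588.

\bibitem[BER24]{BER24} E.~Bodish, B.~Elias and D.~E.~V.~Rose, \emph{Spin link homology}, arXiv:2407.00189.

\bibitem[BK01]{BK01} B.~Bakalov and A.~Kirillov, Jr., \emph{Lectures on tensor categories and modular functors}, Univ. Lecture Ser. \textbf{21}, Amer. Math. Soc., 2001.

\bibitem[CE23]{CE23} D.~Copeland and C.~Edie-Michell, \emph{Classification of pivotal tensor categories with fusion rules related to $SO(4)$}, J. Algebra (2023).

\bibitem[GK91]{GK91} A.~M.~Gavrilik and A.~U.~Klimyk, \emph{$q$-deformed orthogonal and pseudo-orthogonal algebras and their representations}, Lett. Math. Phys. \textbf{21} (1991), 215--220.

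\bibitem[KW93]{KW93} D.~Kazhdan and H.~Wenzl, \emph{Reconstructing monoidal categories}, I.~M.~Gelfand Seminar, Adv. Soviet Math. \textbf{16}, Part 2, Amer. Math. Soc., 1993, 111--136.

\bibitem[Le82]{Le82} D.~Leonard, \emph{Orthogonal polynomials, duality and association schemes}, SIAM J. Math. Anal. \textbf{13} (1982), 656--663.

\bibitem[Li15]{Li15} Z.~Liu, \emph{Yang--Baxter relation planar algebras}, arXiv:1507.06030.

\bibitem[LWW25]{LWW25} K.~Lu, W.~Wang and A.~Weekes, \emph{Shifted twisted Yangians of quasi-split ADE types}, arXiv:2512.19998.

\bibitem[LWW26]{LWW26} K.~Lu, W.~Wang and A.~Weekes, \emph{Shifted affine iquantum groups of quasi-split ADE types}, arXiv preprint, March 2026.

\bibitem[MPS17]{MPS17} S.~Morrison, E.~Peters and N.~Snyder, \emph{Categories generated by a trivalent vertex}, Selecta Math. \textbf{23} (2017), 817--868.

\bibitem[Sa06]{Sa06} S.~Sawin, \emph{Quantum groups at roots of unity and modularity}, J. Knot Theory Ramifications \textbf{15} (2006), 1245--1277.

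\bibitem[Te01]{Te01} P.~Terwilliger, \emph{Two linear transformations each tridiagonal with respect to an eigenbasis of the other}, Linear Algebra Appl. \textbf{330} (2001), 149--203.

\bibitem[TW05]{TW05} I.~Tuba and H.~Wenzl, \emph{On braided tensor categories of type BCD}, J. Reine Angew. Math. \textbf{581} (2005), 31--69.

\bibitem[We87]{We87} H.~Wenzl, \emph{On sequences of projections}, C. R. Math. Rep. Acad. Sci. Canada \textbf{9} (1987), 5--9.

\bibitem[We12]{We12} H.~Wenzl, \emph{On centralizer algebras for spin representations}, Comm. Math. Phys. \textbf{314} (2012), 243--263.

\bibitem[We20]{We20} H.~Wenzl, \emph{Dualities for spin representations}, arXiv:2005.11299.

\bibitem[Wo88]{Wo88} S.~L.~Woronowicz, \emph{Tannaka--Krein duality for compact matrix pseudogroups. Twisted $SU(N)$ groups}, Invent. Math. \textbf{93} (1988), 35--76.

\end{thebibliography}

\end{document}
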